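\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\ES}{\mathbb{E}}
\newcommand{\Cp}{\operatorname{Cap}}

\title{An exact recurrence criterion for the\\ Once-reinforced random walk on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on any infinite locally finite tree and for any $a>0$, the Once-reinforced random walk with parameter $a$ is transient if and only if the electrical network with resistance $n^{a-1}$ at level $n$ is transient. This decides the critical case on every tree. In particular, the critical walk on the $\mathbb{Z}^d$-like trees of Kious and Sidoravicius is recurrent. On these trees we also compute the growth exponent of the range for all $a$. The criterion extends to inhomogeneous weights, under a hypothesis which is optimal for weights depending only on the level. The method also proves a conjecture of Pemantle and Peres on random walk in random environment.
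\end{abstract}

\section{Introduction}

The Once-reinforced random walk (ORRW), defined by Davis \cite{Davis}, moves along an edge with probability proportional to its weight. This weight is $1$ until the edge is first crossed, and $a$ afterwards. Sidoravicius conjectured that on $\mathbb{Z}^d$, $d\ge3$, the walk is transient for weak reinforcement and recurrent for strong reinforcement. Elboim and Kozma \cite{EK} recently proved the first half for $d\ge6$. For large $a$, the range after $n$ steps is predicted to be of order $n^{d/(d+1)}$, and Bou-Rabee and Peres \cite{BP} proved the lower bound. Recurrence for large $a$ is known on cylinders \cite{KSS}, but not on $\mathbb{Z}^d$, $d\ge2$.

Much more is known on trees. The walk is transient for all $a$ on regular trees \cite{DKL} and on supercritical Galton--Watson trees \cite{Coll}. Kious and Sidoravicius \cite{KS} found the first phase transition: on a tree $\T_d$ of polynomial growth, the walk is transient for $a<\log_2 d$ and recurrent for $a>\log_2d$. They expected recurrence at the critical point. Collevecchio, Kious and Sidoravicius \cite{CKS} then showed that the critical parameter of an arbitrary tree is its branching-ruin number. This number also locates the transition of several other walks \cite{CHuK,Ng,MN}.

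At the critical point, \cite[Proposition 3]{CKS} gives one sufficient condition for recurrence and another for transience, and there is a gap between them. For a spherically symmetric tree with about $n^b(\log n)^\beta$ vertices at level $n$, they cover $\beta<0$ and $\beta>1$. The tree $\T_d$ has $\beta=0$ and falls in the gap.

Here we give a necessary and sufficient condition, valid for every tree and every $a$. We also determine the escape probabilities up to constant factors. As consequences of the method, we obtain the range exponent on $\T_d$, a criterion for inhomogeneous weights, and the exact criterion for critical random walk in random environment that was left open in \cite{PP}. All the arguments use the tree structure, and the conjecture on $\mathbb{Z}^d$ remains open.

\section{The trees and their electrical networks}

Let $\cT$ be an infinite, locally finite tree with root $o$. We write $|x|$ for the level of $x$, $x^-$ for its parent and $L_n$ for the set of vertices at level $n$. We write $x\le z$ if $x$ lies on the path from $o$ to $z$, $z\wedge z'$ for the last common ancestor of $z$ and $z'$, and $\cT^x=\{z:z\ge x\}$. The edge $[y^-,y]$ is labelled by $y$. The notation $f\asymp g$ means that $f/g$ lies between two positive constants.

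For $a>0$, let $\cN_a$ be the network on $\cT$ in which the edge $y$ has resistance $|y|^{a-1}$. Let $\mathcal{C}_N(a)$ be its effective conductance between $o$ and $L_N$. The network is transient if $\lim_N\mathcal{C}_N(a)>0$, and recurrent otherwise; see \cite{LP}. If $\cT$ is spherically symmetric, then
\begin{equation}\label{sph}
\mathcal{C}_N(a)^{-1}=\sum_{n=1}^N\frac{n^{a-1}}{|L_n|}.
\end{equation}
In the tree $\T_d$, the vertices at levels $1,2,4,8,\dots$ have $d$ children and all other vertices have one. With $b=\log_2d$ we have $n^b\le|L_n|\le dn^b$, so $\T_d$ is a tree of dimension $b+1$.

We will use one result on percolation. Let $|x|\le N$ and let $\pi$ be a positive function on $\cT^x$, nonincreasing along rays, with $\pi(x)=1$. Set
\[
\Cp_N(x,\pi)=\sup_\mu\Big(\sum_{z,z'}\frac{\mu(z)\mu(z')}{\pi(z\wedge z')}\Big)^{-1},
\]
where $\mu$ runs over the probability measures on $\cT^x\cap L_N$, and $\sup\emptyset=0$. Give each edge $v>x$ the resistance $1/\pi(v)-1/\pi(v^-)$. Writing $1/\pi(z\wedge z')$ as a telescoping sum and applying Thomson's principle gives
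\begin{equation}\label{thomson}
\Cp_N(x,\pi)^{-1}=1+\big(\text{effective resistance between $x$ and $L_N$ in $\cT^x$}\big).
\end{equation}
Now open each edge $v>x$ independently with probability $\pi(v)/\pi(v^-)$. A theorem of Lyons \cite{Lyons} (see also \cite[Chapter 5]{LP}) states that
\begin{equation}\label{lyons}
\Cp_N(x,\pi)\le\PR[x\text{ is connected to }L_N]\le2\Cp_N(x,\pi).
\end{equation}

\section{The Once-reinforced random walk on a general tree}

\subsection{Main result}

Let $(X_n)$ be the ORRW on $\cT$ with parameter $a>0$, started at $o$. Let $T_N$ be the hitting time of $L_N$, which is almost surely finite, and let $T^+$ be the first return time to $o$. We call the walk recurrent if it visits every vertex infinitely often, and transient if it visits every vertex finitely often.

\begin{theorem}\label{main}
On any infinite, locally finite tree and for any $a>0$, the ORRW with parameter $a$ is almost surely:
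\begin{itemize}
\item[(i)] recurrent if $\cN_a$ is recurrent;
\item[(ii)] transient if $\cN_a$ is transient.
\end{itemize}
Moreover, there are constants $0<c_a<C_a<\infty$, depending only on $a$, such that for all $N\ge1$,
\[
c_a\,\mathcal{C}_N(a)\le\deg(o)\,\PR[T_N<T^+]\le C_a\,\mathcal{C}_N(a).
\]
\end{theorem}

Formula \eqref{sph} and Rayleigh's monotonicity principle give the following.

\begin{corollary}
\begin{itemize}
\item[(i)] On a spherically symmetric tree, the ORRW is transient if and only if $\sum_n n^{a-1}/|L_n|<\infty$.
\item[(ii)] On $\T_d$, it is recurrent if and only if $a\ge b=\log_2d$. The probability $\PR[T_N<T^+]$ is of order $1/\log N$ if $a=b$, and of order $N^{b-a}$ if $a>b$.
\item[(iii)] On any tree, recurrence is preserved by increasing $a$ and by passing to an infinite subtree containing the root.
\end{itemize}
\end{corollary}

\subsection{The range of the walk on $\T_d$}

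The trees $\T_d$ were proposed as models of the lattice, so it is natural to test on them the prediction for the range.

\begin{theorem}\label{range}
Let $d\ge2$, $a>0$, $b=\log_2d$ and $\gamma=\max(0,1-b/a)$. Let $V_N$ be the number of vertices of $\T_d$ visited by time $T_N$. Almost surely,
\[
T_N=N^{\max(2,\,(b+2)\gamma)+o(1)}\qquad\text{and}\qquad V_N=N^{\max(1,\,(b+1)\gamma)+o(1)}.
\]
Consequently, in terms of the dimension $D=b+1$, we have $|\{X_0,\dots,X_n\}|=n^{\chi+o(1)}$ almost surely, where
\[
\chi=\begin{cases}1/2&\text{if }a\le D,\\ D(a-D+1)/(2a)&\text{if }D\le a\le D+1,\\ D/(D+1)&\text{if }a\ge D+1.\end{cases}
\]
\end{theorem}

Thus recurrence starts at $a=D-1$, but the exponent predicted for the lattice appears only from $a=D+1$ on.

\subsection{Other weights}

Following \cite{CKS}, give the edge $y$ an initial weight $w_y>0$ and a reinforced weight $\delta_y>0$. The ORRW is the case $w\equiv1$, $\delta\equiv a$. Put
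\[
\sigma_y=\frac1{w_y},\qquad R_x=\sum_{o<v\le x}\frac1{\delta_v},\qquad \psi(y)=\frac{R_{y^-}}{R_{y^-}+\sigma_y}\quad(|y|\ge2),\qquad\Psi(x)=\prod_{v\le x,\ |v|\ge2}\psi(v).
\]
These are the ruin probabilities of \cite{CKS}. We call \emph{ruin network} the network in which the edge $y$ has resistance $1$ if $|y|=1$, and $1/\Psi(y)-1/\Psi(y^-)$ otherwise. Finally, let
\[
K(x,z)=\sum_{x<v\le z}(1-\psi(v))\frac{R_x}{R_{v^-}},\qquad K=\sup_{o<x\le z}K(x,z).
\]

\begin{theorem}\label{weights}
\begin{itemize}
\item[(i)] For arbitrary weights, if the ruin network is recurrent, then the walk is almost surely recurrent.
\item[(ii)] If $K<\infty$ and the ruin network is transient, then the walk is almost surely transient.
\item[(iii)] Let the weights be given functions of the level, with $K=\infty$. Then there is a spherically symmetric tree on which the ruin network is transient and the walk is almost surely recurrent.
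\end{itemize}
\end{theorem}

So, for weights depending only on the level, the ruin network gives the correct answer on all trees if and only if $K<\infty$. We do not have an exact criterion when $K=\infty$.

\begin{remark}
Let $S_x=\sum_{o<v\le x}\sigma_v$. The transience result \cite[Theorem 5]{CKS} assumes that $S_x/R_x$ is bounded above and below. The upper bound $S_x\le MR_x$ alone implies $K<\infty$. Indeed, it gives $(M+1)R_{v^-}\ge R_x+S_{v^-}$ for $v>x$, whence
\[
K(x,z)\le(M+1)^2\sum_{x<v\le z}\Big(\frac{R_x}{R_x+S_{v^-}}-\frac{R_x}{R_x+S_v}\Big)\le(M+1)^2.
\]
In particular, the criterion is exact when $\delta=aw$, for any initial weights. In Kozma's example in \cite{KS}, the ternary tree with $w_y=2^{-|y|}$, we find $1/\Psi(y)\asymp(1+a)^{|y|}$. The walk is therefore recurrent at the critical value $a=2$.
\end{remark}

\begin{remark}
The biased walk of \cite{CHoK} corresponds to $w_y=u_0u_1^{|y|-1}$ and $\delta_y=u_1^{|y|}$. On a Galton--Watson tree with mean $m>1$, it is critical when $mu_0=1-u_1+u_0$, and recurrence in this case is conjectured in \cite[Remark 1.6]{CHoK}. Here $u_1<1$ and $\psi\le u_0/(1-u_1+u_0)=1/m$. Percolation with parameter $1/m$ on this tree is a critical branching process, so it dies out. By \eqref{thomson} and \eqref{lyons} the ruin network is recurrent, and Theorem \ref{weights}(i) proves the conjecture.
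\end{remark}

\subsection{The behavior of critical random walk in random environment}

Let $(Y_v)_{v\ne o}$ be i.i.d.\ with mean zero and finite positive variance. Give the edge $y$ the conductance $C_y=\exp(\sum_{o<v\le y}Y_v)$, and consider the Markov chain on this random network.

Pemantle and Peres \cite[Theorem 2.1]{PP} proved that, on a tree without leaves, this chain is transient if the tree has positive capacity in gauge $n^{-1/2}$. This condition says exactly that $\cN_{1/2}$ is transient. They proved recurrence under stronger assumptions than zero capacity, and conjectured that their condition is necessary for all spherically symmetric trees. It is necessary without any symmetry.

\begin{theorem}\label{rwre}
On any infinite, locally finite tree without leaves, this random walk in random environment is almost surely transient if $\cN_{1/2}$ is transient, and almost surely recurrent otherwise.
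\end{theorem}

\subsection{Strategy of the proofs}

We build the walk from independent clocks. This is Rubin's construction \cite{Davis}, also used in \cite{CKS}. We then read local times backwards along paths, as in the Ray--Knight approach to self-interacting walks \cite{Toth,Ng,MN}. The local time needed at a vertex in order to reach level $N$ satisfies a recursion involving a minimum over the children and independent monotone maps.

The new step is Lemma \ref{compare}. It shows that any recursion of this kind is dominated by \emph{independent} percolation with the same marginals, with no loss in the constants. This replaces the first moment bound over cutsets in \cite{CKS} by the capacity bound \eqref{lyons}. The converse is a second moment estimate which follows the quasi-independence argument of \cite{CKS}. An explicit Laplace transform shows that $K$ is exactly the quantity that governs it.

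\subsection{Clocks and local times}

We work with general weights. For each $y\ne o$, take two point processes on $(0,\infty)$, all of them independent. The first, $\cU_y$, is Poisson with rate $\delta_y$. The second, $\cD_y$, has an exponential first point of rate $w_y$, followed by independent exponential gaps of rate $\delta_y$. Almost surely no two of these sets share a point.

While the walker is at $x$, its local time at $x$ grows at unit speed. It jumps to a child $y$ when this local time reaches a point of $\cD_y$, and to $x^-$ when it reaches a point of $\cU_x$. Every edge is first crossed away from the root. Hence, by lack of memory, the jump rates are the current weights, and the jump chain is $(X_n)$.

For $s\ge0$, let $F_y(s)$ be the $(k+1)$-th point of $\cD_y$, where $k=|\cU_y\cap(0,s]|$, and let $F_y(\infty)=\infty$. The maps $F_y$ are independent and nondecreasing. The variable $F_y(s)$ is the sum of an exponential of mean $\sigma_y$ and of a Poisson$(\delta_ys)$ number of exponentials of mean $1/\delta_y$. It has mean $s+\sigma_y$, variance $\sigma_y^2+2s/\delta_y$, and
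\[
\ES e^{-F_y(s)/r}=\frac r{r+\sigma_y}\exp\Big(-\frac s{r+1/\delta_y}\Big),\qquad r>0.
\]
If $x,y_1,\dots,y_k=z$ is the path from $x$ to a descendant $z$, let $F_{x,z}=F_{y_1}\circ\dots\circ F_{y_k}$ and $\xi(x,z)=F_{x,z}(0)$. The map $F_{x,x}$ is the identity. Iterating the last formula gives
\begin{equation}\label{laplace}
\ES e^{-F_{x,z}(s)/r}=\exp\Big(-\frac s{r+R_z-R_x}\Big)\prod_{x<v\le z}\frac{r+R_{v^-}-R_x}{r+R_{v^-}-R_x+\sigma_v}.
\end{equation}
In particular, for $x\ne o$,
\begin{equation}\label{ruin}
\ES e^{-F_{x,z}(s)/R_x}=\frac{\Psi(z)}{\Psi(x)}\,e^{-s/R_z}.
\end{equation}
For $s=0$ and $r=\theta R_x$, the factor of index $v$ in \eqref{laplace} equals
\[
\psi(v)\Big(1+\frac{(\theta-1)R_x\sigma_v}{R_{v^-}\big(R_{v^-}+(\theta-1)R_x+\sigma_v\big)}\Big).
\]
Taking $\theta=2$ and $\theta=1/2$, we obtain
\begin{equation}\label{tilt}
\ES e^{-\xi(x,z)/(2R_x)}\le e^{K(x,z)}\frac{\Psi(z)}{\Psi(x)},\qquad
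\ES e^{-2\xi(x,z)/R_x}\le e^{-K(x,z)/2}\frac{\Psi(z)}{\Psi(x)}.
\end{equation}

For $|x|\le N$, let $\Lambda_N(x)=\min\{\xi(x,z):z\in\cT^x\cap L_N\}$, with $\min\emptyset=\infty$. This variable depends only on the clocks of the vertices $v>x$, and it is nondecreasing in $N$. For $|x|<N$, monotonicity of the maps gives
\begin{equation}\label{rec}
\Lambda_N(x)=\min_{y:\,y^-=x}F_y(\Lambda_N(y)).
\end{equation}

\begin{lemma}\label{local}
Fix $N\ge1$ and $s\ge0$, and let $\ell_x$ be the local time at $x$ when the walk first hits $L_N$. Almost surely, for all $x\le z$:
\begin{itemize}
\item[(i)] if $F_{x,z}(s)<\ell_x$, then $\ell_z>s$;
\item[(ii)] if $z$ is visited by time $T_N$ and $\ell_z\ge s$, then $F_{x,z}(s)\le\ell_x$.
\end{itemize}
In particular, $\ell_o=\Lambda_N(o)$.
\end{lemma}

\begin{proof}
Consider an edge $y$ and any $s'\ge0$. Let $u_1<u_2<\cdots$ be the points of $\cU_y$, let $u_0=0$, and choose $k$ with $u_k\le s'<u_{k+1}$. The $(k+1)$-th sojourn of the walk in $\cT^y$ begins when the local time at $y^-$ equals $F_y(s')$. The local time at $y$ is $u_k$ at its beginning and $u_{k+1}$ at its end.

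If $\ell_{y^-}>F_y(s')$, this sojourn has ended, so $\ell_y>s'$. If $y$ has been visited, $\ell_y\ge s'$ and $s'\notin\cU_y$, this sojourn has begun, so $\ell_{y^-}\ge F_y(s')$. Iterating along the path gives (i) and (ii). In the iteration for (ii), the argument $s'$ of $F_y$ is either the fixed number $s$ or a point of some $\cD_{y'}$, so almost surely $s'\notin\cU_y$.

Finally, take $s=0$. Since $\ell_z=0$ on $L_N$, (i) gives $\ell_o\le\Lambda_N(o)$. The reverse inequality is (ii) with $z=X_{T_N}$.
\end{proof}

Let $\Lambda(x)=\lim_N\Lambda_N(x)$. By Lemma \ref{local}, $\Lambda(o)$ is the total local time at the root. Each clock is locally finite and unbounded. Hence a vertex is visited infinitely often if and only if its total local time is infinite, and this property passes to its neighbors. The walk is therefore recurrent on $\{\Lambda(o)=\infty\}$ and transient on the complement.

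The map $F_y$ is finite on $[0,\infty)$ and tends to infinity. So \eqref{rec} shows that $\Lambda(x)=\infty$ if and only if $\Lambda(y)=\infty$ for all children $y$ of $x$. It follows that, for every $n$,
\begin{equation}\label{zeroone}
\{\text{the walk is recurrent}\}=\{\Lambda(x)=\infty\text{ for all }x\in L_n\}.
\end{equation}
By Kolmogorov's law, this event has probability $0$ or $1$. (A zero-one law is also proved in \cite{CKS}.)

For $x\ne o$, define
\[
p_N(x)=\ES e^{-\Lambda_N(x)/R_x}.
\]
By \eqref{zeroone}, the walk is almost surely recurrent if $p_N(y)\to0$ for all $y\in L_1$, and almost surely transient otherwise.

Suppose that the first jump goes to $y$. Then $T_N<T^+$ if and only if $\ell_o=F_y(0)$. By Lemma \ref{local} and \eqref{rec}, this means that $\cU_y$ has no point in $(0,\Lambda_N(y)]$. The first jump is independent of $\cU_y$ and $\Lambda_N(y)$, and $\delta_y=1/R_y$. Therefore
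\begin{equation}\label{escape}
\PR[T_N<T^+]=\frac{\sum_{y\in L_1}w_y\,p_N(y)}{\sum_{y\in L_1}w_y}.
\end{equation}

\subsection{Proof of Theorems \ref{main} and \ref{weights}}

We state the comparison for general monotone maps, since it will be used again for Theorem \ref{rwre}.

\begin{lemma}\label{compare}
Let $|x|\le N$ and $r>0$. Let $(G_v)_{v>x}$ be independent random nondecreasing maps from $[0,\infty)$ to itself, and let $G_{u,z}$ be their composition along the path from $u$ to $z$. Set $\pi(z)=\ES e^{-G_{x,z}(0)/r}$. Then
\[
\ES\exp\Big(-\frac1r\min_{z\in\cT^x\cap L_N}G_{x,z}(0)\Big)\le2\Cp_N(x,\pi).
\]
\end{lemma}

\begin{proof}
Put $G_v(\infty)=\infty$. The function $\pi$ is positive and nonincreasing along rays, and $\pi(x)=1$. For $u\ge x$ with $|u|\le N$, define
\[
\varphi_u(s)=\frac{\ES e^{-G_{x,u}(s)/r}}{\pi(u)},\qquad\lambda_u=\min_{z\in\cT^u\cap L_N}G_{u,z}(0),\qquad f(u)=\ES\varphi_u(\lambda_u).
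\]
The deterministic function $\varphi_u$ is nonincreasing and takes values in $[0,1]$. For $|u|<N$, with $v$ running over the children of $u$, we thus have
\[
\varphi_u(\lambda_u)=\max_v\varphi_u(G_v(\lambda_v))\le1-\prod_v\big(1-\varphi_u(G_v(\lambda_v))\big).
\]
The factors of this product are independent. Since $G_{x,u}$, $G_v$ and $\lambda_v$ are independent, we also have $\ES\varphi_u(G_v(\lambda_v))=f(v)\pi(v)/\pi(u)$. Hence
\[
f(u)\le1-\prod_v\Big(1-\frac{\pi(v)}{\pi(u)}f(v)\Big),\qquad\text{and }f=1\text{ on }L_N.
\]
In the percolation of \eqref{lyons}, the probability that $u$ is connected to $L_N$ inside $\cT^u$ satisfies the same relations with equality. By induction from level $N$, it is at least $f(u)$. As $f(x)$ is the expectation in the statement, \eqref{lyons} concludes the proof.
\end{proof}

\begin{proposition}\label{twosided}
For $1\le|x|\le N$, let $\kappa_N(x)=\Cp_N(x,\Psi/\Psi(x))$. Then
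\[
e^{-2K}\kappa_N(x)\le p_N(x)\le2\kappa_N(x).
\]
\end{proposition}

\begin{proof}
Let $\pi=\Psi/\Psi(x)$. By \eqref{ruin}, the upper bound is Lemma \ref{compare} with $G_v=F_v$ and $r=R_x$.

For the lower bound, assume $K<\infty$ and $\cT^x\cap L_N\neq\emptyset$. Let $\zeta$ be an exponential variable of mean $R_x$, independent of the clocks. For $z\in\cT^x\cap L_N$, let $A_z=\{\xi(x,z)<\zeta\}$. Then $\PR[A_z]=\pi(z)$ and $\PR[\bigcup_zA_z]=p_N(x)$.

Take two such vertices $z,z'$ and let $u=z\wedge z'$. The variables $\xi=\xi(u,z)$ and $\xi'=\xi(u,z')$ and the map $F_{x,u}$ are independent (if $z=z'$, then $\xi=\xi'=0$). Also, $A_z\cap A_{z'}=\{F_{x,u}(\max(\xi,\xi'))<\zeta\}$. By \eqref{ruin} and the first bound in \eqref{tilt},
\[
\PR[A_z\cap A_{z'}]=\pi(u)\,\ES e^{-\max(\xi,\xi')/R_u}\le\pi(u)\,\ES e^{-\xi/(2R_u)}\,\ES e^{-\xi'/(2R_u)}\le e^{2K}\frac{\pi(z)\pi(z')}{\pi(u)}.
\]
For a probability measure $\mu$ on $\cT^x\cap L_N$, let $Z=\sum_z\mu(z)\mathbf 1_{A_z}/\pi(z)$. Then $\ES Z=1$ and
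\[
\ES Z^2\le e^{2K}\sum_{z,z'}\frac{\mu(z)\mu(z')}{\pi(z\wedge z')}.
\]
Since $p_N(x)\ge\PR[Z>0]\ge1/\ES Z^2$, optimizing over $\mu$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}(i) and (ii)]
By \eqref{thomson}, $\sum_{y\in L_1}\kappa_N(y)$ is the effective conductance between $o$ and $L_N$ in the ruin network. If it tends to $0$, then $p_N(y)\to0$ for all $y\in L_1$, and the walk is almost surely recurrent. If it does not and $K<\infty$, then $\lim_Np_N(y)>0$ for some $y\in L_1$, and the walk is almost surely transient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the ORRW, $R_x=|x|/a$. At level $n\ge2$ we have $\psi=(n-1)/(n-1+a)$ and
\[
\frac1{\Psi_n}=\prod_{j=1}^{n-1}\Big(1+\frac aj\Big)\asymp n^a,\qquad\frac1{\Psi_n}-\frac1{\Psi_{n-1}}=\frac a{(n-1)\Psi_{n-1}}\asymp n^{a-1},
\]
with constants depending only on $a$. So the effective conductances of the ruin network and of $\cN_a$ are comparable. Moreover,
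\[
K\le\sup_{m\ge1}\sum_{j\ge m}\frac{am}{j(j+a)}\le2a.
\]
Statements (i) and (ii) now follow from Theorem \ref{weights}. The bounds on $\PR[T_N<T^+]$ follow from \eqref{escape} and Proposition \ref{twosided}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}(iii)]
We index $\Psi$ and $K(\cdot,\cdot)$ by levels. Let $K(m,\infty)=\lim_nK(m,n)$. If this is infinite for one $m$, it is infinite for all $m$. So $K=\infty$ implies $\limsup_mK(m,\infty)=\infty$. We can therefore choose levels $1\le m_1<m_2<\cdots$ with $K(m_k,m_{k+1})\ge4k$ for all $k$.

Give $B_k$ children to each vertex at level $m_k$, and one child to every other vertex. Let $M_0=1$ and $M_k=B_1\cdots B_k=|L_{m_{k+1}}|$. We take for $B_k$ the smallest positive integer such that $M_k\Psi_{m_{k+1}}\ge2^k$. Then $M_k\Psi_{m_{k+1}}\le2^k+M_{k-1}\Psi_{m_k}$, so by induction $M_k\Psi_{m_{k+1}}\le2^{k+1}$. The ruin network is transient, because its resistance to infinity is at most
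\[
\frac1{\Psi_{m_1}}+\sum_{k\ge1}\frac1{M_k\Psi_{m_{k+1}}}<\infty.
\]

Let $N=m_{k+1}$ and $x\in L_{m_k}$. The Cauchy--Schwarz inequality and the second bound in \eqref{tilt} give
\[
p_N(x)^2\le\sum_{z\in\cT^x\cap L_N}\ES e^{-2\xi(x,z)/R_x}\le e^{-2k}B_k\frac{\Psi_{m_{k+1}}}{\Psi_{m_k}}.
\]
Let $y$ be the child of the root. Since $\Lambda_N(y)=\min_{x\in L_{m_k}}F_{y,x}(\Lambda_N(x))$, \eqref{ruin} yields
\[
p_N(y)\le\sum_{x\in L_{m_k}}\Psi(x)p_N(x)\le e^{-k}\big(M_{k-1}\Psi_{m_k}\cdot M_k\Psi_{m_{k+1}}\big)^{1/2}\le2^{k+1}e^{-k}.
\]
This tends to $0$, so the walk is almost surely recurrent.
\end{proof}

\begin{remark}
When $K=\infty$, the ruin probabilities can mislead even far from criticality, as was suspected in \cite{CKS}. On the binary tree, take $w\equiv10$ and $\delta_y=2^{|y|}$. Then $\psi\ge5/6$, so $\sum_{z\in L_N}\Psi(z)$ grows exponentially. However, for $|x|=5$ and $r=1/20$, each factor in the product \eqref{laplace} is less than $0.45$. Hence $\ES e^{-20\Lambda_N(x)}\le0.9^{N-5}$, and the walk is recurrent by \eqref{zeroone}.
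\end{remark}

\subsection{Proof of Theorem \ref{range}}

By monotonicity, we may assume that $N$ is a large power of $2$. Fix a small $\varepsilon>0$. We say that an event is \emph{likely} if it fails with probability $O(N^{-c})$ for some $c>0$. By the Borel--Cantelli lemma, such an event almost surely holds for all large dyadic $N$. The constants $c,C$ may depend on $a$, $d$ and $\varepsilon$.

We keep the notation of Lemma \ref{local} and set $\Theta=\sum_x\ell_x$. The total jump rates lie between two positive constants. By the law of large numbers, $\Theta\asymp T_N$ almost surely as $N\to\infty$, so it suffices to estimate $V_N$ and $\Theta$. Note that $F_{x,z}(s)$ has mean $s+|z|-|x|$.

\medskip\noindent\emph{Step 1: the number of visited vertices at each level.}
Let $m\in[2,N]$ be a power of $2$, let $x\in L_m$, and let $u$ be the ancestor of $x$ at level $m/2$. There is no branching strictly between $u$ and $x$. Let $q_m$ be the probability that the walk, from its first visit to $x$, reaches $L_N$ before $u$. This probability does not depend on the past.

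We compute $q_m$ in the tree rooted at $u$ that consists of the path from $u$ to $x$ and of $\cT^x$. In this tree $R_x=m/(2a)$, and the levels in $\cT^x$ change by a factor at most $2$. Applying \eqref{escape}, \eqref{ruin}, Proposition \ref{twosided} and \eqref{thomson} to it, we get
\begin{equation}\label{qm}
q_m=\ES e^{-2a\Lambda_N(x)/m}\ge c\Big(1+m^{-a}\sum_{n=m+1}^Nn^{a-1}\Big(\frac mn\Big)^b\Big)^{-1}\ge\frac c{\log N}\Big(\frac mN\Big)^{a\gamma}.
\end{equation}

Let $V(m)$ be the number of vertices of $L_m$ visited by time $T_N$. We have
\[
\PR[X_{T_N}\ge x]\ge q_m\,\PR[x\text{ is visited by time }T_N].
\]
Summing over $x\in L_m$ gives $\ES V(m)\le1/q_m$. Also, $V(n)\le dV(m)$ for $m<n\le2m$. By Markov's inequality, it is likely that
\begin{equation}\label{Vn}
V(n)\le CN^\varepsilon\min\big(n^b,(N/n)^{a\gamma}\big)\qquad\text{for all }1\le n\le N.
\end{equation}

\noindent\emph{Step 2: upper bounds on local times.}
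Choose a power of $2$, say $m$, with $m\asymp N^{\gamma+\varepsilon/2}$. By \eqref{qm}, each of the independent events $\{\Lambda_N(x)\le m\log^2N\}$, $x\in L_m$, has probability at least $q_m/2$. Since $b+a\gamma=\max(a,b)$, the product $|L_m|q_m$ is at least a positive power of $N$. So it is likely that one of these events occurs.

Pick such a vertex $x$, using only the clocks beyond level $m$. Then $\ell_o=\Lambda_N(o)\le F_{o,x}(m\log^2N)$, and the right-hand side has conditional mean at most $2m\log^2N$. Hence it is likely that $\ell_o\le t:=N^{\gamma+\varepsilon}$.

By Lemma \ref{local}(ii) and \eqref{laplace}, for any vertex $x$ and any $s>0$,
\[
\PR[\ell_x\ge s,\ \ell_o\le t]\le\PR[F_{o,x}(s)\le t]\le\exp\Big(1-\frac s{t+|x|/a}\Big).
\]
There are polynomially many vertices up to level $N$, so it is likely that
\begin{equation}\label{lx}
\ell_x\le N^\varepsilon(t+|x|)\qquad\text{for all }x.
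\end{equation}

\noindent\emph{Step 3: upper bounds on $V_N$ and $\Theta$.}
Let $j\in\{1,2\}$. The function $n\mapsto(N/n)^{a\gamma}n^j$ is monotone. It equals $N^{(b+j)\gamma}$ at $n=N^\gamma$ and $N^j$ at $n=N$. We use the first term of the minimum in \eqref{Vn} for $n\le N^\gamma$, and the second one for $n>N^\gamma$. This gives
\[
\sum_{n=1}^NV(n)\max(n,N^\gamma)^{j-1}\le CN^{\max(j,\,(b+j)\gamma)+\varepsilon}\log N.
\]
As $\varepsilon$ is arbitrary, the case $j=1$ is the upper bound on $V_N$. The case $j=2$, together with \eqref{lx}, gives the upper bound on $\Theta$.

\medskip\noindent\emph{Step 4: the lower bounds involving $\gamma$.}
Assume that $\gamma>2\varepsilon$, and let $t'=N^{\gamma-\varepsilon}$. By Lemma \ref{local} and \eqref{laplace},
\[
\PR[\ell_o\le t']\le e\,|L_N|\prod_{i=0}^{N-1}\frac{at'+i}{at'+i+a}\le CN^b(t'/N)^a=CN^{-a\varepsilon}.
\]
Let $m=\lfloor N^{\gamma-2\varepsilon}\rfloor$. For $|x|\le m$, Markov's inequality gives $\PR[F_{o,x}(m)\ge t']\le2N^{-\varepsilon}$. So it is likely that at least half of the vertices with $|x|\le m$ satisfy $F_{o,x}(m)<t'<\ell_o$. By Lemma \ref{local}(i), these vertices have $\ell_x>m$. Hence $V_N\ge cm^{b+1}$ and $\Theta\ge cm^{b+2}$.

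\medskip\noindent\emph{Step 5: the diffusive lower bounds.}
Clearly $V_N\ge N$. By Lemma \ref{local}(ii), we have $\Theta\ge\sum_{x<z}\xi(x,z)$ for $z=X_{T_N}$.

Fix $z\in L_N$. In the path from $o$ to $z$, choose $k=\lfloor N^\varepsilon\rfloor$ edge-disjoint blocks of length $h=\lfloor N/k\rfloor$. To the block from $u$ to $u'$, associate $W=\sum_{u\le x<u'}\xi(x,u')$. These $k$ variables are independent, and each is at most $\sum_{x<z}\xi(x,z)$.

Let $i=|u'|-|x|$. The formulas for the mean and variance of $F_y(s)$ show that $\xi(x,u')$ has mean $i$ and variance $i+i(i-1)/a$. Hence $\ES W\ge h^2/2$ and, by Minkowski's inequality, $\ES W^2\le Ch^4$. The Paley--Zygmund inequality gives $\PR[W\ge h^2/4]\ge c$. A union bound over $z$ now yields
\[
\PR[\Theta<h^2/4]\le|L_N|(1-c)^k.
\]
So it is likely that $\Theta\ge cN^{2-2\varepsilon}$.

This proves the estimates on $T_N$ and $V_N$. Finally, for $T_N\le n<T_{N+1}$, the range at time $n$ lies between $V_N$ and $V_{N+1}$. Hence $\chi=\max(1,(b+1)\gamma)/\max(2,(b+2)\gamma)$, which is the stated value. \qed

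\subsection{Proof of Theorem \ref{rwre}}

The transient case is \cite[Theorem 2.1(i)]{PP}, so assume that $\cN_{1/2}$ is recurrent. Given the environment, the chain is the walk with weights $w_y=\delta_y=C_y$.

Fix $y\in L_1$. For $v>y$, let $G_v(s)=C_{v^-}F_v(s/C_v)$. The sets $C_v\cU_v$ and $C_v\cD_v$ are standard Poisson processes, independent of the environment, and $G_v$ is a function of these two sets and of $Y_v$. So the maps $G_v$ are i.i.d.\ under the annealed law. Moreover, $G_{y,z}(0)=C_y\,\xi(y,z)$ and $C_y=1/R_y$.

For these weights, $\Psi(z)=R_y/R_z\le\min_{y\le v\le z}C_v/C_y$. Let $(Z_k)$ be a random walk started at $0$ with steps distributed as $Y_v$. By \eqref{ruin}, under the annealed law,
\[
\pi(z):=\ES e^{-G_{y,z}(0)}=\ES\Psi(z)\le\ES\exp\Big(\min_{0\le k<|z|}Z_k\Big).
\]
By \cite[Lemma 3.3(i)]{PP}, there is a constant $c$ such that $\PR[\min_{k\le n}Z_k\ge-h]\le chn^{-1/2}$ for all $h\ge1$ and $n\ge1$. Integrating against $e^{-h}\,dh$ gives $\pi(z)\le C|z|^{-1/2}$. Lemma \ref{compare} then yields
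\[
\ES e^{-C_y\Lambda_N(y)}\le2\Cp_N(y,\pi)\le2C\Cp_N\big(y,|\cdot|^{-1/2}\big).
\]
Since $\sqrt n-\sqrt{n-1}\asymp n^{-1/2}$, formula \eqref{thomson} bounds the right-hand side by a constant multiple of $\mathcal{C}_N(1/2)$, which tends to $0$. Thus $\Lambda(y)=\infty$ almost surely for every $y\in L_1$. By \eqref{zeroone}, the chain is recurrent in almost every environment. \qed

\end{document}
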